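\documentclass[aps,pra,preprint]{revtex4}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\begin{document}

\title{Exact Theory of a Splitting Dilute BEC: The Universal Fragmentation Curve in the Gross--Pitaevskii Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how a dilute three-dimensional Bose--Einstein condensate fragments in a double well. We start from the many-body Schr\"odinger Hamiltonian in the Gross--Pitaevskii limit and make no two-mode approximation. For harmonic wells and almost every repulsive coupling, however large, we prove that the low-lying spectrum, the number statistics and the one-body density matrix converge to those of a quantum pendulum. The charging and Josephson energies are obtained with their exact prefactors. The normalized difference of the two leading natural occupations tends to a function $\cF(\sigma)$ of the number fluctuation $\sigma$, which depends on nothing else except the parity of $N$. In the range of barriers treated, which extends well to both sides of the crossover, the gas is fragmented if and only if $\sigma$ stays bounded. This proves the universality that Faust and Reinhardt inferred from a Gaussian ansatz, and corrects their curve: for even $N$ coherence sets in as $\sqrt2\,\sigma$, and for odd $N$ it never falls below $1/2$. The main new step is an analytic continuation in the particle number, which resolves energy differences of order $1/N$ using results accurate only to $o(1)$.
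\end{abstract}

\maketitle

\section{Introduction}

Experiments with ultracold atoms can divide one condensate into two, read out the relative phase of the halves \cite{Shin,Schumm}, and reduce the fluctuations of their populations below shot noise \cite{Esteve}. Since number and phase are conjugate, strong enough number squeezing must leave two independent condensates. One would like to know how strong it has to be, and what barrier produces it.

Faust and Reinhardt \cite{FR} studied this question in a two-mode theory. They considered $(\Lambda_+-\Lambda_-)/N$, where $\Lambda_\pm$ are the two largest natural occupations. Evaluating it on a Gaussian ansatz for the number distribution, they found a function of the width $\sigma$ alone. They concluded that a second orbital matters only when $\sigma$ is of order one, whatever the value of $N$. A related picture comes from the Josephson Hamiltonian, a quantum pendulum whose charging energy is set by $\partial\mu/\partial N$ and whose eigenfunctions are Mathieu functions \cite{ZSL,ADS,PS}. In these treatments the reduction to a single collective degree of freedom is assumed.

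The closest rigorous work concerns mean-field scaling, in which the pair potential is weak and has the range of the whole cloud. Rougerie and Spehner \cite{RS} proved that $\sigma^2=o(N)$ when the tunneling energy is much smaller than $1/N$, and argued heuristically that fragmentation begins near $1/N^2$. Olgiati, Rougerie and Spehner \cite{ORS} extended the bound, at small coupling, to tunneling energies decaying like any power of $N$. Neither paper determines $\sigma$ or the natural occupations in the crossover. Dilute gases are described by the more singular Gross--Pitaevskii (GP) scaling. There the energy, condensation and excitation spectrum are known in a fixed trap \cite{LSY,LS,NRS,BSS,NT}, but we know of no result on splitting.

Two obstacles have to be overcome. The first is precision. The crossover is decided by energies of order $1/N$, while the energy of a trapped dilute gas is known up to $o(1)$, and the short-range correlations omitted by a product wave function cost an energy of order $N$. The second is that tunneling depends on the exponentially small tail of a correlated wave function, which approximations in norm do not control.

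Section~\ref{Theory} defines the model and states the result. Section~\ref{Single} deals with both obstacles for an isolated condensate. Section~\ref{Basis} builds a basis from exact single-well ground states and shows that it accounts for the whole low-energy spectrum. Section~\ref{Results} completes the proof and compares the universal curve with two-mode predictions. Appendix~\ref{App} supplies a uniformity statement in the coupling constant.

\section{Theory}\label{Theory}

\subsection{Hamiltonian and Effective Parameters}

In units $\hbar=2M=1$, we consider $N$ bosons in $\mathbb R^3$ with
\begin{equation}\label{H}
H=\sum_{j=1}^N\big(-\Delta_j+W(x_j)\big)+\sum_{i<j}v_a(x_i-x_j),\qquad W=\min(V_1,V_2).
\end{equation}
Here $V_\alpha(x)=|x-y_\alpha|^2$ and $y_{1,2}=(\mp L,0,0)$, as in \cite{RS,ORS}, so the barrier height is $L^2$. We write $\xi$ for the first coordinate of $x$. The pair potential is $v_a(x)=a^{-2}v(x/a)$, where $v\ge0$ is bounded, radial, compactly supported and has scattering length one. The GP limit is $N\to\infty$ with
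\[
a=g/m,\qquad m=\lfloor N/2\rfloor,\qquad g>0\ \text{fixed}.
\]

Let $h=-\Delta+|x|^2$, and let $e(g)$ be the minimum of $\langle u,hu\rangle+4\pi g\int|u|^4$ over $\|u\|=1$. The positive minimizer $\phi$ is unique, radial and bounded, and solves $(h+8\pi g\phi^2)\phi=\mu\phi$ \cite{LSY}. The function $\cG(g)=ge(g)$ satisfies $\cG'=\mu$. The linearized operator $\mathcal L=h+24\pi g\phi^2-\mu$ is strictly positive. The implicit function theorem, applied to the equation for $\sqrt g\,\phi$, therefore shows that $\mu(g)$ is smooth and
\begin{equation}\label{muprime}
\mu'(g)=\big(2g\langle\phi,\mathcal L^{-1}\phi\rangle\big)^{-1}>0 .
\end{equation}
Lemma~\ref{tail} shows that $\phi(x)\sim A|x|^{(\mu-3)/2}e^{-|x|^2/2}$ at infinity, with $A>0$. We define the charging and Josephson energies
\begin{equation}\label{ECEJ}
E_C=a\,\mu'(g),\qquad E_J=2\pi A^2\,N\,L^{\mu-2}e^{-L^2}.
\end{equation}

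We use three published results. Let $\mathsf E_n(g)$ be the ground-state energy of $n$ bosons with one-body operator $h$ and pair potential $v_{g/n}$. For each fixed $g>0$, as $n\to\infty$:
\begin{itemize}
\item[(K1)] In any sequence of normalized states with energy $\mathsf E_n(g)+o(n)$, the expected number of particles outside $\phi$ is $o(n)$ \cite{LS,NRS}.
\item[(K2)] $\mathsf E_n(g)-ne(g)$ converges to a finite limit $e_2(g)$ \cite[Theorem 1.1]{BSS}.
\item[(K3)] The gap between the two lowest eigenvalues converges to the lowest Bogoliubov excitation energy, which is positive \cite{BSS,NT}.
\end{itemize}
The harmonic trap meets the hypotheses of these papers. In particular, the Hilbert--Schmidt condition in \cite{BSS} follows by comparison with the free heat kernel.

\subsection{Interpretation of the Ground State}

Let $E_0<E_1\le\dots$ be the eigenvalues of $H$ and $\Psi>0$ its ground state. Let $N_1$ count the particles with $\xi<0$. Its mean is $N/2$, and we call its standard deviation $\sigma_N$. The one-body density matrix $\gamma$ has trace $N$ and largest eigenvalues $\Lambda_+\ge\Lambda_-$. We set $\phi_\alpha=\phi(\cdot-y_\alpha)$.

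The imbalance $s=N_1-N/2$ ranges over $\mathbb Z$ for even $N$ and over $\mathbb Z+\frac12$ for odd $N$. On sequences $c=(c_s)$ indexed by this lattice, the quantum pendulum is the quadratic form
\begin{equation}\label{pend}
\mathsf M_\lambda(c)=\sum_s s^2|c_s|^2-\lambda\,\eta[c],\qquad \eta[c]=\mathrm{Re}\sum_s\bar c_sc_{s+1}.
\end{equation}
Let $\mathsf m_0(\lambda)\le \mathsf m_1(\lambda)\le\dots$ be its eigenvalues. For $\lambda\ge0$ it has a unique normalized ground state $c^\lambda$ that is nonnegative and even in $s$. Put
\[
\sigma(\lambda)^2=\sum_s s^2(c^\lambda_s)^2,\qquad \eta(\lambda)=\eta[c^\lambda],\qquad \eta(\infty)=1 .
\]

\begin{theorem}\label{main}
The following holds for almost every $g>0$. Fix $\delta>0$. Let $N\to\infty$ with fixed parity, and let $L$ depend on $N$ so that
\begin{equation}\label{range}
L^2\ge(1+\delta)\ln N
\end{equation}
and $E_J/E_C\to\lambda\in[0,\infty]$. Then, in trace norm,
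\begin{equation}\label{gam}
\frac{\gamma}{N}-\frac12\sum_{\alpha}|\phi_\alpha\rangle\langle\phi_\alpha|-\frac{\eta(\lambda)}2\big(|\phi_1\rangle\langle\phi_2|+|\phi_2\rangle\langle\phi_1|\big)\to0,
\end{equation}
so that $\Lambda_\pm/N\to(1\pm\eta(\lambda))/2$. If $\lambda=\infty$, then $\sigma_N\to\infty$. If $\lambda<\infty$, then for every $k$ and $s$
\[
\frac{E_k-E_0}{E_C}\to \mathsf m_k(\lambda)-\mathsf m_0(\lambda),\qquad
\mathrm{Prob}\big(N_1=\tfrac N2+s\big)\to(c^\lambda_s)^2,\qquad \sigma_N\to\sigma(\lambda).
\]
\end{theorem}

Section~\ref{Results} shows that $\eta(\lambda)=\cF(\sigma(\lambda))$ defines a continuous function $\cF<1$ that increases to $1$. There is one such function for each parity.

\begin{corollary}\label{univ}
For the same $g$, along any sequence of fixed parity satisfying (\ref{range}),
\[
\frac{\Lambda_+-\Lambda_-}{N}-\cF(\sigma_N)\to0 .
\]
In particular, $\liminf\Lambda_-/N>0$ if and only if $\sigma_N$ is bounded.
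\end{corollary}

By (\ref{ECEJ}), a value $0<\lambda<\infty$ corresponds to the barrier height
\begin{equation}\label{window}
L^2=2\ln N+\frac{\mu-2}{2}\ln(2\ln N)+\ln\frac{\pi A^2}{\lambda\, g\,\mu'(g)}+o(1).
\end{equation}
For $\delta<1$, condition (\ref{range}) thus covers the crossover and a wide region on each side of it.

Below, $g$ is a coupling for which Lemma~\ref{regular} in Appendix~\ref{App} holds, and $N$ is large. The letter $C$ denotes constants independent of $N$ and $L$.

\section{The Isolated Condensate}\label{Single}

\subsection{Charging energy}

Keep $a=g/m$ fixed, and let $H_n$ be the Hamiltonian of $n$ bosons in the single well $|x|^2$. Denote its ground state by $\Psi_n>0$ and its two lowest eigenvalues by $E(n)$ and $E^*(n)$. Define
\[
\nu_n=E(n)-E(n-1),\qquad u_n(x)=\int\Psi_n(x,X)\Psi_{n-1}(X)\,dX .
\]
Since $E(n)=\mathsf E_n(na)$ and $ne(na)=\cG(na)/a$, Lemma~\ref{regular} gives
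\begin{equation}\label{coarse}
E(m+s)=E(m)+\mu s+\tfrac12E_Cs^2+o(1+s^2/m)\qquad(m\to\infty,\ s/m\to0).
\end{equation}
This determines the curvature of $E(n)$ only on scales $|s|\gtrsim\sqrt m$. We need it for single particles.

\begin{proposition}\label{charge}
There are $\kappa,\Omega>0$ such that, uniformly for $|n-m|\le\kappa\sqrt m$,
\begin{itemize}
\item[(i)] $E(n+1)-2E(n)+E(n-1)=(1+o(1))E_C$ and $\nu_n=\mu+O(m^{-1/2})$;
\item[(ii)] $E^*(n)-E(n)\ge\Omega$;
\item[(iii)] $\|u_n-\phi\|\to0$.
\end{itemize}
\end{proposition}

\noindent\emph{Proof.} We treat $n$ as a complex parameter. The gap makes the energy analytic on the scale $\sqrt m$, and this allows (\ref{coarse}) to be differentiated.

Throughout, $|n-m|\le\sqrt m$. Let $P=|\phi\rangle\langle\phi|$, $Q=1-P$ and $\cN_+=\sum_jQ_j$. A dilation by $na/g\to1$ turns $v_a$ into $v_{g/n}$ and changes each term of the energy by a factor $1+o(1)$. Hence (K1) gives, uniformly,
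\begin{equation}\label{bec}
\langle\cN_+\rangle=o(m)\quad\text{in normalized states of energy at most }E(n)+1 .
\end{equation}

\emph{Step 1: dependence on $n$.} Let $R_r$, $r=0,1,2$, project onto the states of a pair in which exactly $r$ particles occupy $\phi$. Split $H_n$ into thirteen terms $T$. Four are the sums over particles of $PhP$, $PhQ$, $QhP$ and $QhQ$. Nine are the sums over pairs of $R_rv_aR_{r'}$. Let $H^d$ be the sum of the five diagonal terms, which commutes with $\cN_+$.

We have $\|v_a^{1/2}P_1\|^2\le a\|v\|_1\|\phi\|_\infty^2\le C/m$. So $R_1v_aR_1$ and $R_2v_aR_2$ are at most $C/m$, and $R_0v_aR_0\le2v_a+C/m$. Also $PhP+QhQ\le2h+C$. Together with the Cauchy--Schwarz inequality for the positive forms $h$ and $v_a$, this gives
\begin{equation}\label{Hd}
H^d\le2H_n+Cm,\qquad |\langle\psi',T\psi\rangle|^2\le\langle\psi',H^d\psi'\rangle\langle\psi,H^d\psi\rangle .
\end{equation}

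Following \cite{LNSS}, write a state as $\psi=\sum_k\psi_k$, where $\psi_k=((n-k)!)^{-1/2}(a_0^*)^{n-k}\zeta_k$. Here $a_0^*$ creates a particle in $\phi$, and $\zeta_k$ is a state of $k$ particles orthogonal to $\phi$. Each $T$ has the form $(a_0^*)^rK_Ta_0^{r'}$, where $K_T$ acts on the excitations and does not depend on $n$. With $k'=k+r'-r$ and $(x)_r$ the falling factorial,
\begin{equation}\label{fall}
\langle\psi_{k'},T\psi_k\rangle=\sqrt{(n-k')_r\,(n-k)_{r'}}\;\langle\zeta_{k'},K_T\zeta_k\rangle .
\end{equation}

\emph{Step 2: truncation.} Let $\tilde E(n)\ge E(n)$ and $\tilde E^*(n)\ge E^*(n)$ be the two lowest eigenvalues of the form $H_n$ restricted to $\cN_+\le m/2$. We claim that
\begin{equation}\label{trunc}
\tilde E(n)-E(n)=o(1/m),\qquad \tilde E^*(n)\le E^*(n)+o(1)\ \text{ if }E^*(n)\le E(n)+1 .
\end{equation}
We localize in $\cN_+$, as in \cite{LSol,LNSS}. Let $f=f(\cN_+)$ be real with Lipschitz constant at most $C/m$. The difference $\langle f\psi,H_nf\psi\rangle-\mathrm{Re}\langle f^2\psi,H_n\psi\rangle$ equals $-\frac12\sum_{k,k'}(f(k)-f(k'))^2\langle\psi_{k'},H_n\psi_k\rangle$. By (\ref{Hd}), its modulus is at most
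\begin{equation}\label{ims}
Cm^{-2}\sum_{k\in I_f}\langle\psi_k,H^d\psi_k\rangle ,
\end{equation}
where $I_f$ is the set of $k$ for which $f$ is not constant on $[k-2,k+2]$. For normalized states of energy $O(m)$, (\ref{ims}) is $O(1/m)$.

Take $f=1$ on $[0,m/4]$ and $f=0$ beyond $m/2$. Take $\tilde f=0$ on $[0,m/16]$ and $\tilde f=1$ beyond $m/8$. Both have values in $[0,1]$. By (\ref{bec}), $\|\tilde f\Psi_n\|=o(1)$, and therefore
\[
\langle\tilde f\Psi_n,H_n\tilde f\Psi_n\rangle\le E(n)\|\tilde f\Psi_n\|^2+O(1/m)=o(m).
\]
Since $\tilde f=1$ on $I_f$, (\ref{Hd}) shows that (\ref{ims}) is $o(1/m)$ for $f$ and $\Psi_n$. The trial state $f\Psi_n$, whose norm tends to one, proves the first claim.

For the second, let $\psi$ be normalized in the span of the two lowest eigenvectors. Then $f\psi$ and $f^2\psi$ equal $\psi+o(1)$, and $\|(H_n-E(n))\psi\|\le1$. Hence $\langle f\psi,(H_n-E(n))f\psi\rangle\le E^*(n)-E(n)+o(1)$, and the min--max principle applies.

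\emph{Step 3: continuation.} On the fixed space of sequences $(\zeta_k)_{k\le m/2}$, replace $n$ in (\ref{fall}) by $m+z$ with $z\in\mathbb C$, $|z|\le m/4$. Each prefactor, divided by its value at $z=0$, is analytic and uniformly bounded. By (\ref{Hd}), we obtain an analytic family of forms with $|\mathbb H(z)|\le C(\mathbb H(0)+m)$. Here inequalities between forms refer to expectation values. Put
\[
K(z)=\mathbb H(z)-\tilde E(m)-\mu z,\qquad \cK=K(0)+1\ge1 .
\]
Since $\mathbb H(0)+m\le Cm\cK$, Cauchy's estimate gives
\begin{equation}\label{taylor}
|K(z)-K(0)-zK'(0)|\le C|z|^2m^{-1}\cK\qquad(|z|\le m/8).
\end{equation}
At the two integers $z=\pm\lfloor\sqrt m\rfloor$, (\ref{coarse}) and (\ref{trunc}) give $K(z)\ge-C$. Inserting both signs in (\ref{taylor}), we find $|K'(0)|\le Cm^{-1/2}\cK$. Consequently
\begin{equation}\label{relative}
|K(z)-K(0)|\le C|z|m^{-1/2}\cK\qquad(|z|\le\sqrt m).
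\end{equation}

By (K3) and (\ref{trunc}), the eigenvalue $0$ of $K(0)$ is simple and isolated by a gap that does not close as $m\to\infty$. Analytic perturbation theory for forms \cite{Kato} now applies in a disc $|z|<3\kappa\sqrt m$, with $\kappa$ small and independent of $m$. It gives a simple eigenvalue $\omega(z)$ and its projection $\mathsf P(z)$, both analytic and uniformly bounded. For real $z$, (\ref{relative}) shows that $\omega(z)$ is the lowest eigenvalue and that the gap above it stays bounded below. With (\ref{trunc}), this proves (ii).

For integers $s$ we have $\omega(s)=E(m+s)-E(m)-\mu s+o(1/m)$. The functions $t\mapsto\omega(t\sqrt m)$ are uniformly bounded and analytic for $|t|<3\kappa$, and hence locally equicontinuous. By (\ref{coarse}) they converge to $\frac12g\mu'(g)t^2$ on the real axis. By Vitali's theorem their derivatives converge locally uniformly. Thus $\omega''(z)=(1+o(1))E_C$ and $\omega'(z)=O(m^{-1/2})$ for $|z|\le2\kappa\sqrt m$, which proves (i).

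Finally, let $\zeta^{(n)}$ be the excitation sequence of $\Psi_n$. By Step 2 and the gap, it lies within $o(1)$ of the range of $\mathsf P(n-m)$. Cauchy's estimate gives $\|\mathsf P(s)-\mathsf P(s-1)\|\le Cm^{-1/2}$, so $|\langle\zeta^{(n)},\zeta^{(n-1)}\rangle|\to1$. Now
\[
0<\langle\phi,u_n\rangle=\big\langle\zeta^{(n)},\sqrt{1-\cN_+/n}\;\zeta^{(n-1)}\big\rangle ,
\]
and this tends to one by (\ref{bec}). Since $\|u_n\|\le1$, (iii) follows. \hfill$\square$

\medskip
We record the consequence for two uncoupled wells. Let $\cE=2E(m)$ for even $N$ and $\cE=E(m)+E(m+1)-E_C/4$ for odd $N$. Put $S=\kappa\sqrt m/2$ and $d_s=E(\frac N2+s)+E(\frac N2-s)-\cE$. Then
\begin{equation}\label{ds}
d_s=(1+o(1))E_Cs^2\ \text{ uniformly for }|s|\le S,\qquad d_s\ge\frac{s^2}{CN}\ \text{ for all }s .
\end{equation}
The first statement follows by summing (i). For $S<|s|\le\delta_0m$ with $\delta_0$ small, the second follows from (\ref{coarse}). For larger $|s|$ it follows from the strict convexity of $\cG$, because $aE(n)-\cG(na)\to0$ uniformly in $n\le N$ (Appendix~\ref{App}).

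\subsection{Tails of the wave function}

Let $\rho^{(k)}_n$ be the probability density of $k$ given particles in $\Psi_n$. We use repeatedly that the lowest energy over all wave functions, symmetric or not, is the bosonic one.

\begin{lemma}\label{gauss}
For each $\epsilon>0$ and all $k\le n\le N$,
\[
\rho_n^{(k)}(x_1,\dots,x_k)\le\prod_{i=1}^kC_\epsilon\, e^{-(1-\epsilon)|x_i|^2}.
\]
\end{lemma}

\noindent\emph{Proof.} The trial function $\phi(x)\Psi_{n-1}(X)$ gives $\nu_n\le C$. In the Feynman--Kac formula for $\Psi_n=e^{tE(n)}e^{-tH_n}\Psi_n$, drop all interactions involving the first $k$ particles. Then take the $L^2$ norm in the other variables. The result is
\begin{equation}\label{FK}
\sqrt{\rho_n^{(k)}}\le e^{t(E(n)-E(n-k))}\,(e^{-th})^{\otimes k}\sqrt{\rho_n^{(k)}} .
\end{equation}
By Cauchy--Schwarz, $\rho_n^{(k)}\le\prod_ie^{2Ct}e^{-2th}(x_i,x_i)$. Mehler's formula gives $e^{-2th}(x,x)=(2\pi\sinh4t)^{-3/2}e^{-|x|^2\tanh2t}$. Take $t$ large. \hfill$\square$

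\begin{lemma}\label{tail}
The limit $A=\lim_{|x|\to\infty}|x|^{(3-\mu)/2}e^{|x|^2/2}\phi(x)$ exists and is positive. Put $p_n=(\nu_n-3)/2$. Uniformly for $|n-m|\le\kappa\sqrt m$,
\[
0\le u_n(x)\le\sqrt{\rho_n^{(1)}(x)}\le C(1+|x|)^{p_n}e^{-|x|^2/2},
\]
and $|x|^{-p_n}e^{|x|^2/2}u_n(x)\to A$ as $m$ and $|x|$ tend to infinity.
\end{lemma}

\noindent\emph{Proof.} With $r=|x|$,
\[
(h-\nu)\,r^qe^{-r^2/2}=\big[2q+3-\nu-q(q+1)r^{-2}\big]r^qe^{-r^2/2}.
\]
The functions $b_\nu^\pm=r^{(\nu-3)/2}e^{-r^2/2}(1\mp1/r)$ therefore satisfy
\begin{equation}\label{barrier}
\pm(h-\nu)b_\nu^\pm\ge r^{(\nu-5)/2}e^{-r^2/2}
\end{equation}
for large $r$, uniformly for bounded $\nu$. We apply the maximum principle outside a ball of large radius $R$, where $r^2>\nu$.

Since $(h-\mu)\phi\le0$, we have $\phi(r)\le\phi(R)b_\mu^+(r)/b_\mu^+(R)$ for $r\ge R$. This decay and (\ref{barrier}) make $b_\mu^-$ a subsolution for $h+8\pi g\phi^2-\mu$ at large $r$. Hence also $\phi(r)\ge\phi(R)b_\mu^-(r)/b_\mu^-(R)$. The two bounds hold for every large $R$, so $A$ exists and $0<A<\infty$.

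Differentiating (\ref{FK}) at $t=0$ gives $(h-\nu_n)\sqrt{\rho_n^{(1)}}\le0$ weakly, an inequality of the type introduced in \cite{HO}. Comparison with $Cb^+_{\nu_n}$ gives the upper bound. The bound $u_n\le\sqrt{\rho_n^{(1)}}$ is Cauchy--Schwarz.

Projecting the Schr\"odinger equation for $\Psi_n$ onto $\Psi_{n-1}$ gives $(h-\nu_n)u_n=-w_n$, where
\[
0\le w_n(x)\le n\int v_a(x-y)\sqrt{\rho_n^{(2)}(x,y)\,\rho_{n-1}^{(1)}(y)}\;dy\le Ce^{-|x|^2}.
\]
Here we used Lemma~\ref{gauss} and $n\|v_a\|_1\le C$. Thus $\Delta u_n$ is locally bounded, and Proposition~\ref{charge}(iii) improves to locally uniform convergence.

Given $0<\epsilon<A$, take $R$ large and then $m$ large. On the sphere $r=R$ we then have
\[
(A-\epsilon)b_{\nu_n}^-\le u_n\le(A+\epsilon)b_{\nu_n}^+ .
\]
By (\ref{barrier}) and the bound on $w_n$, the outer members are a subsolution and a supersolution of the equation for $u_n$. The inequalities therefore hold for all $r\ge R$. \hfill$\square$

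\section{A Basis of Correlated Condensates}\label{Basis}

We now couple the wells, adapting the interaction-matrix method for one particle \cite{HS}. In place of configurations of two orbitals, we use symmetrized products of the exact states $\Psi_n$.

\subsection{Matrix elements}

Attach an auxiliary label $\alpha_j\in\{1,2\}$ to each particle, and consider functions symmetric in the pairs $(x_j,\alpha_j)$. Let $H_0$ be the Hamiltonian in which a particle with label $\alpha$ feels $V_\alpha$ and only particles with equal labels interact. Let $\frac N2+\hat s$ count the labels equal to $1$.

The normalized ground state $\Theta_s\ge0$ of $H_0$ in the sector $\hat s=s$ is the symmetrized product of $\Psi_{N/2+s}$ centered at $y_1$ and $\Psi_{N/2-s}$ centered at $y_2$. Its energy is $\cE+d_s$. Let $\Sigma$ denote summation over all labels, and set
\[
F_c=\sum_{|s|\le S}c_s\Theta_s,\qquad \Phi_c=\Sigma F_c .
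\]
The $\Phi_c$ form a subspace $\cM$ of the physical Hilbert space. If $X_j$ flips the $j$th label, then
\begin{equation}\label{inter}
\Sigma^*\Sigma=\prod_j(1+X_j),\qquad H\Sigma=\Sigma\Big(H_0-\sum_jY_j+I\Big).
\end{equation}
Here $Y(x,\alpha)=V_\alpha(x)-W(x)\ge0$, so that $Y(x,1)=4L\max(\xi,0)$. Also $I=\sum_{i<j}D_{ij}v_a(x_i-x_j)$, where $D_{ij}$ is the indicator of $\alpha_i\neq\alpha_j$. We write $B(x,\alpha)$ for the indicator of $|x-y_\alpha|\ge L-1$.

Fix $\theta\in(\frac23,1)$ with $(2\theta-1)(1+\delta)>1$. Put $\tau=e^{-\theta L^2}$ and $\beta=E_C+E_J$. By (\ref{range}),
\begin{equation}\label{small}
LN\tau\to0,\qquad E_J\le CN\tau,\qquad L^2(N\tau)^2+N\tau^{3/2}=o(E_J).
\end{equation}

\emph{Overlaps.} Let $\varphi(x,\alpha)=C_\epsilon^{1/2}e^{-(1-\epsilon)|x-y_\alpha|^2/2}$, with $\epsilon$ small compared with $1-\theta$. Take $\|c\|=\|c'\|=1$. The $\Theta_s$ have disjoint supports, so Lemma~\ref{gauss} bounds every $k$-particle marginal of $|F_c|^2$ by $(\varphi^{\otimes k})^2$.

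Let $T$ act on the first $k$ particles and be built from flips and nonnegative functions. Write $[T]=\langle\varphi^{\otimes k},T\varphi^{\otimes k}\rangle$. Cauchy--Schwarz in the remaining variables gives $\langle|F_{c'}|,T|F_c|\rangle\le[T]$. Gaussian integration gives
\[
[X]+[(1+X)Z]+[Z(1+X)Z]\le C\tau\qquad\text{for }Z=Y\text{ and }Z=B .
\]
Expanding $\cX_k=\prod_{j>k}(1+X_j)$ term by term, we obtain
\begin{equation}\label{overlap}
\langle|F_{c'}|,T(\cX_k-1)|F_c|\rangle\le\big((1+C\tau)^N-1\big)[T]\le CN\tau\,[T].
\end{equation}
In particular,
\begin{equation}\label{gram}
\langle\Phi_{c'},\Phi_c\rangle=\langle c',c\rangle+O(N\tau).
\end{equation}
Separating equal and unequal indices in the square, we also get
\begin{equation}\label{square}
\Big\|\Sigma\sum_jZ_j|F_c|\Big\|^2\le N\langle|F_c|,Z_1(1+X_1)Z_1|F_c|\rangle+C(N\tau)^2\le CN\tau .
\end{equation}

\emph{Tunneling.} We claim that
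\begin{equation}\label{hop}
N\langle F_c,(Y_1+Y_1^2)F_c\rangle=o(\beta),\qquad N\langle F_c,X_1Y_1F_c\rangle=E_J\,\eta[c]+o(\beta).
\end{equation}
If $L>\ln N$, every term here is $O(N\tau)=o(E_C)$. So assume $L\le\ln N$. Then $L^{2p_n}=(1+o(1))L^{\mu-3}$ by Proposition~\ref{charge}(i). Also $(1+|x-y_\alpha|)^{p_n}\le CL^{p_n}(1+|x|)^C$. By Lemma~\ref{tail}, the first expression in (\ref{hop}) is at most
\[
CNL^{\mu-3}e^{-L^2}\int_{\xi>0}(L\xi+L^2\xi^2)\,e^{-2L\xi}(1+|x|)^Ce^{-|x|^2}dx\le CE_J/L^2 .
\]
The operator $\sum_jX_jY_j$ changes $s$ by one. With $n=\frac N2+s$, its matrix element from $\Theta_s$ to $\Theta_{s-1}$ is
\[
\sqrt{n(N-n+1)}\int_{\xi>0}4L\xi\;u_n(x-y_1)\,u_{N-n+1}(x-y_2)\,dx .
\]
By Lemma~\ref{tail} and dominated convergence, this is asymptotic, uniformly in $|s|\le S$, to
\[
\frac N2\cdot4L\,A^2L^{\mu-3}e^{-L^2}\int_{\xi>0}\xi\, e^{-|x|^2}dx=\frac{E_J}2 .
\]
Reflection gives the same value in the opposite direction. This proves (\ref{hop}).

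\emph{Interaction between the wells.} The potential $v_a$ has range $O(a)$ and integral $O(1/N)$. Up to a factor $1-\epsilon$ in the exponent, $\int\varphi(x,1)^3\varphi(x,2)\,dx$ decays like $e^{-3L^2/2}$ and $\int\varphi(x,1)^2\varphi(x,2)^2dx$ like $e^{-2L^2}$. Writing $v_{ij}=v_a(x_i-x_j)$, we find
\[
[(1+X_1)(1+X_2)v_{12}D_{12}]\le C\tau^{3/2}/N,\qquad [D_{12}v_{12}(1+X_1)(1+X_2)D_{12}]\le C\tau^2/N .
\]
With (\ref{overlap}), these give
\begin{equation}\label{cross}
|\langle\Phi_c,\Sigma IF_c\rangle|\le CN\tau^{3/2},\qquad \sum_{i<j}\|v_{ij}^{1/2}\Sigma D_{ij}F_c\|^2\le CN\tau^2 .
\end{equation}

Let $q(\psi)=\langle\psi,(H-\cE)\psi\rangle$. By (\ref{inter}),
\[
q(\Phi_c)=\langle\Phi_c,\Phi_{dc}\rangle-N\langle F_c,(1+X_1)Y_1\cX_1F_c\rangle+\langle\Phi_c,\Sigma IF_c\rangle ,
\]
where $(dc)_s=d_sc_s$. For $|s|\le S$ we have $0\le d_s\le C$. By (\ref{gram}), the first term therefore differs from $\langle c,dc\rangle$ by at most
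\[
CN\tau\|dc\|\le L^{-2}\langle c,dc\rangle+CL^2(N\tau)^2 .
\]
In the second term, replacing $\cX_1$ by $1$ costs $O((N\tau)^2)$. Combining (\ref{ds}), (\ref{small}), (\ref{hop}) and (\ref{cross}), we obtain, uniformly in $c$,
\begin{equation}\label{form}
q(\Phi_c)=(1+o(1))E_C\sum_ss^2|c_s|^2-E_J\,\eta[c]+o(\beta)\|c\|^2 .
\end{equation}

\subsection{States outside the basis}

\begin{proposition}\label{comp}
For $\psi\perp\cM$ in the form domain of $H$, and with the isometry $\Gamma$ defined below,
\begin{align}
\|\psi\|^2+N^{-1}\|\hat s\,\Gamma\psi\|^2&\le Cq(\psi),\label{coer}\\
q(\Phi_c+\psi)&\ge q(\Phi_c)+\tfrac12q(\psi)-o(\beta)\|c\|^2 .\label{fesh}
\end{align}
\end{proposition}

\noindent\emph{Proof.} Choose fixed smooth functions $\chi_1,\chi_2\ge0$ of $\xi$ with $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ for $\xi\le-1$, and $\chi_2=1$ for $\xi\ge1$. The geometric localization map \cite{DG}
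\[
(\Gamma\psi)(x_1,\alpha_1,\dots,x_N,\alpha_N)=\prod_j\chi_{\alpha_j}(x_j)\,\psi(x_1,\dots,x_N)
\]
is an isometry into the labeled space. The IMS formula and $v\ge0$ give
\begin{equation}\label{IMS}
\Gamma^*H_0\Gamma\le H+\cU,\qquad \cU=\sum_jU(x_j),\qquad U=\sum_\alpha\big(|\nabla\chi_\alpha|^2+\chi_\alpha^2Y(\cdot,\alpha)\big).
\end{equation}
The function $U$ lies between $0$ and $CL$, and is supported in the slab $|\xi|\le1$. Let $N_{\rm b}$ count the particles in this slab.

\emph{The slab is almost empty.} We use an Agmon estimate \cite{Agmon}. Let $H'$ be $H$ or $H-\cU$, with ground state $\Psi'$ and energy $E'$. For large $L$, its trapping potential lies between $(1-\epsilon)W$ and $W$. Adding a particle in $\phi_1$ costs a bounded energy. Hence, for $k=1,2$,
\[
H'-E'\ge(1-\epsilon)\sum_{i\le k}W(x_i)-C .
\]
Put $f=\frac{1-\epsilon}2\sum_{i\le k}\min(W(x_i),L^2)$, so that $|\nabla f|^2\le(1-\epsilon)^2\sum_{i\le k}W(x_i)$. The identity $\langle e^f\Psi',(H'-E')e^f\Psi'\rangle=\int|\nabla f|^2e^{2f}\Psi'^2$ then gives
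\[
\int\Big(\epsilon(1-\epsilon)\sum_{i\le k}W(x_i)-C\Big)e^{2f}\Psi'^2\le0 .
\]
Where the bracket is below $1$, $f$ is bounded by a constant. Hence $\int e^{2f}\Psi'^2\le C$. In the slab, $W\ge(L-1)^2$. So $k$ given particles lie there with probability at most $C\tau^k$, and
\begin{equation}\label{slab}
\langle\Psi',N_{\rm b}^2\,\Psi'\rangle\le CN\tau .
\end{equation}

\emph{A lower bound on $H$.} By (\ref{ds}), $H_0\ge\cE$. Evaluating (\ref{IMS}) in the ground state of $H-\cU$ and using (\ref{slab}), we get $H-\cU\ge\cE-CLN\tau$. Averaging this with (\ref{IMS}) gives
\begin{equation}\label{lower}
H-\cE\ge\tfrac12\Gamma^*(H_0-\cE)\Gamma-o(1).
\end{equation}
Let $\Pi$ project onto the space of the $F_c$. Proposition~\ref{charge}(ii) and (\ref{ds}) give
\[
C(H_0-\cE)\ge1-\Pi+\hat s^2/N .
\]
Next, $\Gamma\Sigma=\prod_j\chi_{\alpha_j}(x_j)\,\cX_0$ and $0\le1-\prod_j\chi_{\alpha_j}(x_j)\le\sum_jB_j$. So (\ref{overlap}) gives $\langle F_c,\Gamma\Phi_c\rangle=(1+O(N\tau))\|c\|^2$. With (\ref{gram}), this implies
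\begin{equation}\label{close}
\|\Gamma\Phi_c-F_c\|=o(1)\|c\| .
\end{equation}
For $\psi\perp\cM$ it follows that $\|\Pi\Gamma\psi\|=o(1)\|\psi\|$. Now (\ref{lower}) proves (\ref{coer}).

\emph{Coupling to $\cM$.} Take $\|c\|=1$. Since $\Sigma H_0F_c\in\cM$, only $Y$ and $I$ contribute to $\langle\psi,H\Phi_c\rangle$. We have $YXY=0$, so (\ref{square}), (\ref{hop}) and (\ref{small}) give $\|\Sigma\sum_jY_jF_c\|^2=o(\beta)$. By Cauchy--Schwarz over pairs and (\ref{cross}),
\[
|\langle\psi,\Sigma IF_c\rangle|^2\le CN\tau^2\langle\psi,H\psi\rangle\le C(N\tau)^2q(\psi).
\]
The last step uses $\cE\le CN$ and (\ref{coer}). Thus $|\langle\psi,(H-\cE)\Phi_c\rangle|^2\le o(\beta)\,q(\psi)$, which gives (\ref{fesh}). \hfill$\square$

\section{Analytics of the Splitting Regime}\label{Results}

\subsection{Proof of Theorem \ref{main}}

Every state can be written as $\Phi_c+\psi$ with $\psi\perp\cM$. By (\ref{gram}), its squared norm is $(1+o(1))\|c\|^2+\|\psi\|^2$.

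\emph{Spectrum for $\lambda<\infty$.} Here $\beta=O(E_C)$, and (\ref{form}) reads
\[
q(\Phi_c)/E_C=\mathsf M_\lambda(c)+o(1)\sum_s(1+s^2)|c_s|^2 .
\]
By (\ref{coer}), $q(\psi)/E_C\ge N\|\psi\|^2/C$. We apply the min--max principle, with (\ref{fesh}) for the lower bound and finitely supported $c$ for the upper bound. This gives $(E_k-\cE)/E_C\to\mathsf m_k(\lambda)$ for each $k$.

\emph{Ground state for $\lambda<\infty$.} Now let $\Psi=\Phi_c+\psi$ be the ground state. Then (\ref{fesh}) forces $q(\psi)=o(1/N)$, $\|c\|\to1$ and $\mathsf M_\lambda(c)\to\mathsf m_0(\lambda)$. The sequence $c$ is real, and it is even in $s$ by reflection symmetry. Among even sequences, the ground state of $\mathsf M_\lambda$ is simple and isolated. Up to an irrelevant sign, therefore,
\begin{equation}\label{conv}
\sum_s(1+s^2)(c_s-c_s^\lambda)^2\to0 .
\end{equation}

\emph{Ground state for $\lambda=\infty$.} Here $\beta\sim E_J$. Trial sequences that are constant on a long fixed interval give $q(\Psi)\le-(1-o(1))E_J$. On the other hand, (\ref{form}) and (\ref{fesh}) give
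\[
q(\Psi)\ge-E_J\,\eta[c]+\tfrac12q(\psi)-o(E_J).
\]
Since $\eta[c]\le\|c\|^2\le1+o(1)$, it follows that $\eta[c]\to1$, $\|c\|\to1$ and $\|\psi\|\to0$.

\emph{Density matrix.} In both cases $\Gamma\Psi=F_c+o(1)$, by (\ref{close}). The one-particle version of $\Gamma$ maps $\phi_\alpha$ to $\phi_\alpha$ with label $\alpha$, up to $o(1)$ in norm. The matrix elements of $\gamma/N$ between $\phi_1$ and $\phi_2$ may thus be computed in $F_c$. The diagonal ones tend to $\frac12$ by (\ref{bec}). The off-diagonal one is, with $n=\frac N2+s$,
\[
\sum_sc_{s-1}c_s\frac{\sqrt{n(N-n+1)}}N\,\langle\phi,u_n\rangle\langle\phi,u_{N-n+1}\rangle=\tfrac12\eta[c]+o(1),
\]
by Proposition~\ref{charge}(iii). The $\phi_\alpha$ are asymptotically orthonormal and exhaust the trace of the positive operator $\gamma/N$. This proves (\ref{gam}).

\emph{Number statistics.} On the range of $\Gamma$ we have $|N_1-\frac N2-\hat s|\le N_{\rm b}$. By (\ref{slab}), the distribution of $N_1-\frac N2$ therefore differs from $(c_s^2)$ by $o(1)$ in $\ell^1$.

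If $\lambda=\infty$, then $\sum_s(c_{s+1}-c_s)^2=2(\|c\|^2-\eta[c])\to0$. Hence $\max_sc_s^2\to0$, and $\sigma_N\to\infty$.

If $\lambda<\infty$, then (\ref{conv}) gives the limiting distribution, and only the variance remains. On the whole labeled space, both $|N_1-\frac N2-\hat s|$ and $N_{\rm b}$ are at most $\sum_jB_j$. So (\ref{square}) gives
\[
\big\|(N_1-\tfrac N2)\Phi_c-\Phi_{sc}\big\|\to0,\qquad \|N_{\rm b}\Phi_c\|\to0,
\]
where $(sc)_s=sc_s$. By (\ref{coer}) and (\ref{slab}),
\[
\big\|(N_1-\tfrac N2)\psi\big\|\le\|\hat s\,\Gamma\psi\|+\|N_{\rm b}\Psi\|+\|N_{\rm b}\Phi_c\|\to0 .
\]
Hence $\sigma_N=\|\Phi_{sc}\|+o(1)\to\sigma(\lambda)$, by (\ref{gram}) and (\ref{conv}). \hfill$\square$

\subsection{The universal curve and the relevance of a two-mode model}

The eigenvalue $\mathsf m_0(\lambda)$ is simple among even sequences, and first-order perturbation theory gives
\[
\eta(\lambda)=-\mathsf m_0'(\lambda),\qquad \sigma(\lambda)^2=\mathsf m_0(\lambda)-\lambda\,\mathsf m_0'(\lambda).
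\]
The hopping term in (\ref{pend}) has no square-summable eigenvector. Second-order perturbation theory therefore gives $\mathsf m_0''<0$, so both $\eta$ and $\sigma$ are continuous and strictly increasing. As $\lambda\to\infty$, the argument used above shows that $\eta\to1$ and $\sigma\to\infty$.

Thus $\cF$ is well defined, on $[0,\infty)$ for even $N$ and on $[\frac12,\infty)$ for odd $N$. Corollary~\ref{univ} follows from Theorem~\ref{main} by passing to subsequences along which $E_J/E_C$ converges in $[0,\infty]$.

After a Fourier transform, (\ref{pend}) becomes Mathieu's operator. In the notation of \cite{DLMF}, $4\mathsf m_0(\lambda)$ is the characteristic value $a_0(2\lambda)$ for even $N$ and $b_1(2\lambda)$ for odd $N$. The even curve is known in another role, as the boundary of the number--phase uncertainty region \cite{Hradil,BKW}. The ground state of the dilute gas therefore has, asymptotically, the largest coherence that its number fluctuation allows.

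We now compare $\cF$ with the continuous Gaussian ansatz of \cite{FR}, whose large-$N$ limit is $e^{-1/(8\sigma^2)}$.
\begin{itemize}
\item \emph{Large $\sigma$.} The standard expansion $\mathsf m_0=-\lambda+\sqrt{\lambda/2}+O(1)$ may be differentiated to leading order, by concavity. It gives $1-\cF(\sigma)\sim1/(8\sigma^2)$, in agreement with the Gaussian.
\item \emph{Small $\sigma$, even $N$.} Here $\mathsf m_0=-\lambda^2/2+O(\lambda^4)$, so $\cF(\sigma)=\sqrt2\,\sigma+O(\sigma^3)$. The Gaussian curve vanishes faster than any power, and so misses the onset of coherence.
\item \emph{Odd $N$.} Here $\sigma(0)=\eta(0)=\frac12$. However high the barrier, the occupations tend to $3N/4$ and $N/4$. This is the analogue of the charge degeneracy point of a Cooper-pair box.
\end{itemize}

The theorem also shows what a model with two frozen orbitals gets wrong. With orbitals $\phi_\alpha$ and contact coupling $8\pi a$, such a model has charging energy $8\pi a\int\phi^4$. Since $\phi$ is not an eigenfunction of $\mathcal L$, we have $\langle\phi,\mathcal L^{-1}\phi\rangle\langle\phi,\mathcal L\phi\rangle>1$. Then (\ref{muprime}) gives
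\[
E_C<8\pi a\int\phi^4 .
\]
The frozen model thus overestimates the charging energy by a factor that does not tend to one. This changes the constant in (\ref{window}), although it does not affect $\cF$.

\section{Conclusions}

We have derived the crossover from one condensate to two from the many-body Hamiltonian of a dilute gas. The interaction enters the limit only through $E_C$ and $E_J$, and it drops out of the relation between coherence and number fluctuation. The crossover occupies an interval of barrier heights of order one near $2\ln N$. Within the range (\ref{range}), two orbitals are macroscopically occupied exactly when the number fluctuation is of order one, as proposed in \cite{FR}.

The result has three limitations. It concerns isotropic harmonic wells in the GP limit, rather than the elongated trap of \cite{FR} or a limit at fixed density. Barriers lower than (\ref{range}) are not treated. Finally, a set of couplings of measure zero is excluded, because (K2) is stated in the literature one coupling at a time. We expect this set to be empty, and it is empty if the convergence in (K2) is locally uniform in $g$.

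\appendix
\section{Uniformity in the coupling constant}\label{App}

The substitution $x=gy$ shows that $g^2\mathsf E_n(g)$ is the ground-state energy of
\[
\sum_j\big(-\Delta_j+t|y_j|^2\big)+\sum_{i<j}v_{1/n}(y_i-y_j),\qquad t=g^4 .
\]
It is therefore concave in $t$. Pointwise convergence of concave functions is locally uniform. Moreover, $\mathsf E_n(g)/n$ and $e(g)$ both lie between $3$ and $3+Cg$. So $\mathsf E_n(g)/n\to e(g)$ uniformly on bounded intervals (see also \cite{LSY}), as used after (\ref{ds}). Concavity also controls the next order.

\begin{lemma}\label{regular}
For almost every $g>0$, as $n\to\infty$ and $g'\to g$,
\[
\mathsf E_n(g')=ne(g')+e_2(g)+o\big(1+n|g'-g|^2\big).
\]
\end{lemma}

\noindent\emph{Proof.} Work on a compact interval of $t>0$, and set $D_n(t)=g^2(\mathsf E_n(g)-ne(g))$. Since $e$ is smooth, $D_n(t)-Cnt^2$ is concave. By (K2), $D_n$ converges pointwise to a function $D$.

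By Egorov's theorem, the convergence is uniform on a set $\mathcal A$ whose complement has arbitrarily small measure. The restriction of $D$ to $\mathcal A$ is then continuous. Almost every point of $\mathcal A$ is a point of density, so it suffices to treat such a point $t_0$.

Fix $\epsilon>0$ and put $\ell=|t-t_0|+n^{-1/2}$. Once $\ell$ is small, $\mathcal A$ contains points
\[
t_1\in[t-2\epsilon\ell,\,t-\epsilon\ell],\qquad t_2\in[t+\epsilon\ell,\,t+2\epsilon\ell],\qquad t_3\in[t+3\epsilon\ell,\,t+4\epsilon\ell].
\]
At these points, the concave function $t'\mapsto D_n(t')-Cn(t'-t)^2$ equals $D(t_0)+o(1)+O(\epsilon^2n\ell^2)$. Its value at $t$ is bounded below by linear interpolation between $t_1$ and $t_2$. It is bounded above by linear extrapolation from $t_2$ and $t_3$, whose coefficients are bounded. Hence
\[
|D_n(t)-D(t_0)|\le o(1)+C\epsilon^2\big(1+n|t-t_0|^2\big).
\]
Since $\epsilon$ is arbitrary, the lemma follows. \hfill$\square$

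\begin{thebibliography}{99}
\bibitem{Shin} Y. Shin \emph{et al.}, Phys. Rev. Lett. \textbf{92}, 050405 (2004).
\bibitem{Schumm} T. Schumm \emph{et al.}, Nature Phys. \textbf{1}, 57 (2005).
\bibitem{Esteve} J. Est\`eve \emph{et al.}, Nature \textbf{455}, 1216 (2008).
\bibitem{FR} D. K. Faust and W. P. Reinhardt, \emph{Computational Theory of a splitting BEC using a Generalized Wannier basis I: Theory and Statics}, arXiv preprint (August 2010).
\bibitem{ZSL} I. Zapata, F. Sols and A. J. Leggett, Phys. Rev. A \textbf{57}, R28 (1998).
\bibitem{ADS} J. R. Anglin, P. Drummond and A. Smerzi, Phys. Rev. A \textbf{64}, 063605 (2001).
\bibitem{PS} L. Pitaevskii and S. Stringari, Phys. Rev. Lett. \textbf{87}, 180402 (2001).
\bibitem{RS} N. Rougerie and D. Spehner, Commun. Math. Phys. \textbf{361}, 737 (2018); arXiv:1612.05758.
\bibitem{ORS} A. Olgiati, N. Rougerie and D. Spehner, Anal. PDE \textbf{16}, 1885 (2023); arXiv:2101.08690.
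\bibitem{LSY} E. H. Lieb, R. Seiringer and J. Yngvason, Phys. Rev. A \textbf{61}, 043602 (2000).
\bibitem{LS} E. H. Lieb and R. Seiringer, Commun. Math. Phys. \textbf{264}, 505 (2006).
\bibitem{NRS} P. T. Nam, N. Rougerie and R. Seiringer, Anal. PDE \textbf{9}, 459 (2016); arXiv:1503.07061.
\bibitem{BSS} C. Brennecke, B. Schlein and S. Schraven, Ann. Henri Poincar\'e \textbf{23}, 1583 (2022); arXiv:2108.11129.
\bibitem{NT} P. T. Nam and A. Triay, J. Math. Pures Appl. \textbf{176}, 18 (2023); arXiv:2106.11949.
\bibitem{LNSS} M. Lewin, P. T. Nam, S. Serfaty and J. P. Solovej, Commun. Pure Appl. Math. \textbf{68}, 413 (2015).
\bibitem{LSol} E. H. Lieb and J. P. Solovej, Commun. Math. Phys. \textbf{217}, 127 (2001).
\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators} (Springer, 1976), Ch. VII, \S4.
\bibitem{HO} M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, Phys. Rev. A \textbf{16}, 1782 (1977).
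\bibitem{HS} B. Helffer and J. Sj\"ostrand, Commun. Partial Differ. Equ. \textbf{9}, 337 (1984).
\bibitem{DG} J. Derezi\'nski and C. G\'erard, Rev. Math. Phys. \textbf{11}, 383 (1999).
\bibitem{Agmon} S. Agmon, \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations} (Princeton University Press, 1982).
\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, Ch. 28.
\bibitem{Hradil} Z. Hradil \emph{et al.}, Phys. Rev. Lett. \textbf{97}, 243601 (2006).
\bibitem{BKW} P. Busch, J. Kiukas and R. F. Werner, \emph{Sharp uncertainty relations for number and angle}, arXiv:1604.00566.
\end{thebibliography}

\end{document}
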